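\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\pc}{p_{\mathrm c}}
\newcommand{\pE}{p_{\mathrm E}}
\newcommand{\ps}{p_{*}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Piv}{Piv}

\title{Robust thresholds for all hypergraphs of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to a constant factor, the threshold at which a random hypergraph on $n$ vertices contains any given hypergraph $H$ of bounded maximum degree on at most $n$ vertices. The answer is an explicit formula in the rooted subgraphs of $H$. It decides, for every such $H$, how much of the logarithmic factor in the Kahn--Kalai theorem is needed. The same formula gives the threshold in random sparsifications of sufficiently dense hosts.

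As applications, we show that the threshold of every almost spanning hypergraph of bounded degree has the order of its expectation threshold, and that in the spanning case only subgraphs with at most $\log\log n$ edges can separate the two.

The proof does not use the Kahn--Kalai theorem. We plant a random structure containing $H$ and remove it again piece by piece, controlling each step with Russo's formula.
\end{abstract}

\maketitle

\section{Introduction}

One of the first problems studied for random graphs asks how large $p$ must be for $\mathrm G(n,p)$ to contain a given graph $H$. For fixed $H$, the answer is due to Erd\H{o}s and R\'enyi~\cite{ER} and Bollob\'as~\cite{Bol}: up to a constant factor, it is enough that every subgraph of $H$ is expected to appear. When $H$ is spanning, there is a second obstruction, since every vertex of the random graph has to be used. This is the source of the logarithmic terms in the thresholds for Hamilton cycles~\cite{Pos}, clique tilings~\cite{JKV} and trees of bounded degree~\cite{Mon}.

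The work of Frankston, Kahn, Narayanan and Park~\cite{FKNP} and of Park and Pham~\cite{PP} on the conjecture of Kahn and Kalai~\cite{KK} locates the threshold of any $H$ up to a factor of order $\log n$. This factor may be needed in full, in part or not at all, and so far the matter has been decided one family at a time. The same difficulty arises in robustness problems~\cite{KLS}, where one randomly sparsifies a dense host. There, Joos, Lang and Sanhueza-Matamala~\cite{JLS} treated a large class of cyclical guests and gave a structural condition under which the logarithm can be dropped.

Our main result (Theorem~\ref{thm:main}) settles the question for all guests of bounded degree. It says that, up to a constant factor in $p$, a random hypergraph contains $H$ as soon as enough of its vertices lie in copies of the right rooted subgraphs of $H$.

\smallskip
\textbf{Guest structure.} The guest is an arbitrary uniform hypergraph of bounded degree on at most $n$ vertices. We assume no periodicity, balancedness or bound on the bandwidth. In particular, it may be an expander, and it may have parts of very different densities.

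\smallskip
\textbf{Host structure.} The host is complete or, more generally, has minimum codegree at least $(1-c)n$, where $c>0$ depends only on the uniformity and the maximum degree $\Delta$. For graphs one can take $c=1/(15\Delta)$, which has the correct order in $\Delta$.

\smallskip
\textbf{Proof techniques.} We compare a planted structure with independent random edges by comparing probabilities of pivotality. This is in the spirit of McDiarmid's coupling~\cite{McD} and of the enhancement argument of Aizenman and Grimmett~\cite{AG}. The idea of adding a minimal missing piece to the random graph and then recognising it inside a copy of the guest is adapted from Park and Pham~\cite{PP}. The planted structure uses Montgomery's robustly matchable graphs~\cite{Mon}.

\subsection*{Overview}
Section~\ref{sec:app} presents applications, and Section~\ref{sec:formula} states the main result. The applications are derived in Section~\ref{sec:appproofs}. In Section~\ref{sec:main} we reduce the main result to a series of lemmas, which are proved in Sections~\ref{sec:lower}--\ref{sec:removal}. We close with open problems in Section~\ref{sec:conclusion}.

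\section{Applications}\label{sec:app}

\subsection*{Notation}
Throughout, $k\ge2$ and $\Delta\ge1$ are fixed and $n$ is sufficiently large. Constants hidden in $O(\cdot)$ and $\asymp$ depend only on $k$ and $\Delta$, unless stated otherwise. A \emph{$k$-graph} is a $k$-uniform hypergraph. We write $v(F)$ and $e(F)$ for the numbers of vertices and edges of $F$, and $\delta_{k-1}(F)$ for its minimum codegree. Distances and connectedness refer to the graph in which two vertices are adjacent if they share an edge. Connected $k$-graphs are assumed to have at least one edge.

Let $\cH(n)$ be the family of $k$-graphs with exactly $n$ vertices, at least one edge and maximum vertex degree at most $\Delta$. Isolated vertices are allowed, so this includes smaller guests. For a $k$-graph $G$, we obtain $G_p$ by keeping each edge independently with probability $p$. If $G$ contains $H$, let $\pc(H,G)$ be the value of $p$ for which $\PP[H\subseteq G_p]=1/2$. When $G$ is the complete $k$-graph on $n$ vertices, we write $\pc(H)$. The containment probability tends to $1$ if $p/\pc\to\infty$ and to $0$ if $p/\pc\to0$~\cite{BT}.

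The \emph{expectation threshold} $\pE(H)$ is the least $p$ for which every subgraph of $H$ has at least $1/2$ copies in expectation in the binomial random $k$-graph on $n$ vertices. Markov's inequality gives $\pE(H)\le\pc(H)$.

\subsection*{Almost spanning guests}
Logarithmic terms often disappear once a small fraction of the vertices may be left unused. A well-known example is the theorem of Alon, Krivelevich and Sudakov~\cite{AKS} on trees. We show that this holds for every guest of bounded degree.

\begin{theorem}[Almost spanning guests]\label{thm:almost}
If $H\in\cH(n)$ has at least $b$ isolated vertices, then
\[
\pc(H)=O\Big(\pE(H)\Big(1+\log\frac{n+1}{b+1}\Big)\Big).
\]
In particular, if $b\ge\varepsilon n$, then $\pc(H)\asymp\pE(H)$ with constants depending also on $\varepsilon$.
\end{theorem}

The bound is attained for all $0\le b\le n/2$, for instance by a path on $n-b$ vertices.

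\subsection*{Spanning guests}
Riordan~\cite{Rio00} used the second moment method to obtain thresholds without logarithmic terms for a wide class of graphs. Kahn, Narayanan and Park~\cite{KNP} removed the logarithm for the square of a Hamilton cycle. Their method has been extended to many other guests under various conditions on subgraph densities~\cite{EP,JLS,KMP,Spi,VZ,Zhu}. The next result shows that only very small subgraphs need to be checked.

\begin{theorem}[Small subgraphs]\label{thm:small}
For $H\in\cH(n)$, we have
\[
\pc(H)=O\Big(\pE(H)+\max_F\Big(\frac{N_F\log n}{n^{v(F)}}\Big)^{1/e(F)}\Big),
\]
where $F$ ranges over the connected subgraphs of $H$ with at most $\log\log n$ edges, and $N_F$ is the number of vertices of $H$ that lie in a copy of $F$.
\end{theorem}

Thus $\pc(H)\asymp\pE(H)$ whenever every such $F$ satisfies $n^{v(F)-1}\pE(H)^{e(F)}\ge\log n$.

\subsection*{Symmetric guests}
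Fractional powers of the logarithm occur for tilings with a strictly $1$-balanced tile, as shown by Johansson, Kahn and Vu~\cite{JKV}; see also~\cite{GM,Rio22}. For guests with many symmetries, the power can be read off as follows.

\begin{theorem}[Symmetric guests]\label{thm:sym}
Suppose that every orbit of the automorphism group of $H\in\cH(n)$ has at least $n/t$ vertices. Then, with constants depending also on $t$,
\[
\pc(H)\asymp\max_F\Big(\frac1{n^{v(F)-1}}\Big)^{1/e(F)}+\min_{x\in V(H)}\ \max_{F\ni x}\Big(\frac{\log n}{n^{v(F)-1}}\Big)^{1/e(F)},
\]
where $F$ ranges over the connected subgraphs of $H$ and an empty maximum is zero.
\end{theorem}

This applies to all Cayley graphs of bounded degree, to periodic lattices on tori and to the undirected versions of the closed chains of~\cite{JLS}. For perfect tilings, it is the expression conjectured in~\cite{JKV}.

\subsection*{Dense hosts}
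Allen, B\"ottcher, Kohayakawa and Neve~\cite{ABKN} proved a robust version of the Sauer--Spencer theorem. If $\delta(G)\ge(1-1/(2\Delta)+\gamma)n$, then $G_p$ contains $H$ with high probability once $p\ge Cn^{-1/m_1(H)}\log n$, where $m_1(H)$ is the maximum $1$-density. Under a degree condition of the same order, we obtain the correct order of $p$ for each individual guest.

\begin{theorem}[Dense hosts]\label{thm:dense}
Let $k=2$ and $H\in\cH(n)$. If $G$ is an $n$-vertex graph with $\delta(G)\ge(1-1/(15\Delta))n$, then $\pc(H,G)\asymp\pc(H)$.
\end{theorem}

\section{A formula for thresholds}\label{sec:formula}

\subsection*{Motivation}
A \emph{rooted $k$-graph} is a connected $k$-graph with a distinguished vertex, considered up to isomorphism. For a rooted $k$-graph $F$, put
\[
\mu_p(F)=n^{v(F)-1}p^{e(F)}.
\]
This is an upper bound for the expected number of copies of $F$ rooted at a given vertex of the random $k$-graph. Let $X_F$ be the set of vertices $x\in V(H)$ for which some embedding of $F$ into $H$ sends the root to $x$.

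Given a family $\cF$ of rooted $k$-graphs, one expects at least about $n\exp(-\sum_{F\in\cF}\mu_p(F))$ vertices of the random $k$-graph to be the root of no member of $\cF$. In a copy of $H$, these vertices can only play roles outside $\bigcup_{F\in\cF}X_F$. If there are too few such roles, then there is no copy of $H$.

\begin{definition}[Cover threshold]
Let $H\in\cH(n)$, and let $\cF$ be a non-empty set of rooted $k$-graphs, each of which embeds into $H$. Put
\[
b(\cF)=n-\Big|\bigcup_{F\in\cF}X_F\Big|\qquad\text{and}\qquad\lambda(\cF)=\log\frac{n+1}{b(\cF)+1}.
\]
We call $\cF$ an \emph{obstruction at $p$} if $\sum_{F\in\cF}\mu_p(F)\le\lambda(\cF)$. The \emph{cover threshold} $\ps(H)$ is the largest $p$ at which there is an obstruction.
\end{definition}

If $\cF=\{F\}$ and $X_F$ is small, then the condition reads roughly $n^{v(F)}p^{e(F)}\le|X_F|$. So the definition also includes the first moment obstructions.

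\subsection*{Main result}

\begin{theorem}[Main result]\label{thm:main}
For all $k\ge2$ and $\Delta\ge1$, there are $c,C>0$ such that the following holds for all sufficiently large $n$. Let $H\in\cH(n)$, and let $G$ be an $n$-vertex $k$-graph with $\delta_{k-1}(G)\ge(1-c)n$. Then
\[
\ps(H)/C\le\pc(H)\le\pc(H,G)\le C\ps(H).
\]
\end{theorem}

\subsection*{Outline of the proof}
The work lies in the upper bound. First let $H$ be a perfect matching, and suppose that we may add one uniformly random edge to the random $k$-graph for free. The edge helps only if it is pivotal. By Russo's formula, the probability of this is $O(n^{-k})$ times the derivative of the success probability. Hence the free edge changes the success probability, averaged over densities in $[p,2p]$, by $O(1/(n^kp))$. This remains true in the presence of other free edges, as long as they reveal little about its position. If we can plant $O(n\log n)$ free edges in this way so that they contain a perfect matching, then we can remove them one at a time. The total loss is small once $p\ge Cn^{1-k}\log n$.

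For general $H$, what helps is a connected piece $F$ of the planted structure. We move this piece into the random $k$-graph at a cost of $p^{-e(F)}$. If it was chosen minimally, then all its edges become pivotal. The pivotal edges lie in a single copy of $H$, so they form a $k$-graph of bounded degree. The number of pivotal copies of $F$ is therefore at most $O(1)^{e(F)}$ times the number of pivotal edges, and Russo's formula applies again.

Two more ingredients are needed. To keep positions unpredictable, we first plant a structure that leaves a small fraction of the host unused. Each unused vertex receives lists of roles that it may take over, sampled from distributions that exist because there is no obstruction. Secondly, $H$ may have superexponentially many types of pieces of a given size. We remove the planted structure along short random walks, so that only the logarithm of the number of types enters the estimate.

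\section{Proofs of the applications}\label{sec:appproofs}

Put $d=kΔ$. We use the following standard bounds throughout.
\begin{enumerate}[(C1)]
\item In a $k$-graph of maximum degree at most $\Delta$, a ball of radius $r$ has at most $d^r$ vertices, and each vertex lies in $O(1)^e$ connected subgraphs with $e$ edges.
\item A connected $k$-graph with $e$ edges has at most $ke$ vertices. It has $O(1)^e$ automorphisms if its maximum degree is at most $\Delta$. There are at most $(ke)^{ke}$ rooted $k$-graphs with $e$ edges.
\end{enumerate}
We write $\ps=\ps(H)$. Every family $\cF$ with $\lambda=\lambda(\cF)$ satisfies
\begin{equation}\label{eq:covered}
\frac{n-b(\cF)}{n+1}=1-\exp(-\lambda)\ge\frac{\lambda}{1+\lambda}.
\end{equation}

\begin{proof}[Proof of Theorems~\ref{thm:almost} and~\ref{thm:small}]
Let $\cF$ be an obstruction at $\ps$ and $\lambda=\lambda(\cF)$. By~\eqref{eq:covered}, we have $\sum_{F\in\cF}\mu_{\ps}(F)\le(1+\lambda)\sum_{F\in\cF}|X_F|/n$. So some $F\in\cF$, with $v$ vertices and $e$ edges, satisfies
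\[
\ps\le\big((1+\lambda)|X_F|\,n^{-v}\big)^{1/e}.
\]
By (C1), $H$ contains $j\ge|X_F|/d^{2v}$ disjoint copies of $F$. The expected number of copies of their union is at most $(n^vp^e)^j/j!\le(3n^vp^e/j)^j$. Thus $n^v\pE(H)^e\ge j/6$, and so $\ps=O(\pE(H)(1+\lambda)^{1/e})$.

Isolated vertices lie in no set $X_F$, so Theorem~\ref{thm:almost} follows from Theorem~\ref{thm:main}. For Theorem~\ref{thm:small}, note that $\lambda\le\log(n+1)$. If $e>\log\log n$, then $(1+\lambda)^{1/e}=O(1)$. Otherwise we use the displayed bound and $|X_F|\le N_F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sym}]
Denote the two terms by $p_1$ and $p_2$. Each $X_F$ is a union of orbits. Let $\cF$ be an obstruction at $\ps$. If $b(\cF)=0$, then every vertex lies in a subgraph $F$ with $\mu_{\ps}(F)\le\log(n+1)$, so $\ps\le2p_2$. Otherwise $b(\cF)\ge n/t$, so $\lambda(\cF)\le t$ and $\ps\le tp_1$.

Conversely, a subgraph attaining $p_1$, rooted anywhere, forms an obstruction at $p_1/(2t)$. If $p_2>0$, choose for each of the at most $t$ orbits a subgraph $F$ rooted in that orbit with $\mu_{p_2}(F)\le\log n$. These form an obstruction at $p_2/t$. Now apply Theorem~\ref{thm:main}.
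\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Let $c$ be as in Theorem~\ref{thm:main}, and let $K$ be a large constant. Partition $V(G)$ at random into groups of size $K$, with fewer than $K$ vertices left over. A vertex \emph{dislikes} a group if it has more than $K/(14\Delta)$ non-neighbours in it. By the hypergeometric tail bound and concentration for random permutations, we may fix a partition in which every vertex dislikes at most $\zeta^2n/K$ groups, where $\zeta$ is exponentially small in $K$.

At most $\zeta n/K$ groups are disliked by more than $\zeta n$ vertices. Dissolve these groups, and add their vertices and the leftover vertices to distinct remaining groups. Call two groups \emph{compatible} if no vertex of either disliked the other before the enlargement. Let $G^*$ consist of all pairs of vertices from distinct compatible groups. Each group is incompatible with at most $2\zeta^2n+\zeta n$ others, so $\delta(G^*)\ge(1-c)n$. In $G$, each vertex has at most $K/(13\Delta)$ non-neighbours in any group compatible with its own.

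We claim that every embedding $\psi$ of $H$ into $G^*$ can be turned into an embedding $\varphi$ into $G$ by permuting within the groups. Choose the permutations independently and uniformly. The bad events are $\{\varphi(x)=u,\varphi(x')=u'\}$ with $xx'\in E(H)$ and $uu'\notin E(G)$. Each has probability at most $K^{-2}$. Every vertex of $H$ or $G$ occurs in at most $K(K+1)/13$ of those with positive probability. The local lemma for independent permutations~\cite{HS} states that all these events can be avoided if each has probability at most $\rho$ and shares a point of the domain or range with at most $1/(\exp(1)\rho)$ events, itself included. As $4\exp(1)<13$, the claim follows.

We finish with McDiarmid's coupling~\cite{McD}. For each $f\in E(G^*)$ and each $g\in E(G)$ between the same two groups, take a coin $\xi(f,g)$ with success probability $p$. Say that we \emph{win} if there are $\psi$ and $\varphi$ as above such that $\xi(\psi(xx'),\varphi(xx'))$ succeeds for all $xx'\in E(H)$. If coins with the same $f$ are identical and the others independent, then we win with probability $\PP[H\subseteq G^*_p]$. Each pair $(\psi,\varphi)$ uses at most one coin for each $f$. So making the coins independent, for one $f$ at a time, does not decrease the probability of winning. With independent coins, the edges $g$ having a successful coin appear independently with probability at most $(K+1)^2p$. Hence $\pc(H,G)\le(K+1)^2\pc(H,G^*)=O(\pc(H))$. The reverse inequality is trivial.
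\end{proof}

\section{Proof of the main result}\label{sec:main}

Fix $H$ and $G$ as in Theorem~\ref{thm:main}. We refer to the vertices of $H$ as \emph{roles}. Put $\eta=1/(8d^2)$, and choose constants
\[
1/d\gg1/A\gg1/B\gg c\gg1/n,
\]
each sufficiently small in terms of those before it. Let
\[
r_i=2^i,\qquad n_i=n\exp(-Ar_i),\qquad s=\lfloor n_1\rfloor .
\]
A \emph{level} is an integer $i\ge1$ with $n_i\ge1$. Note that $\exp(r_i)\le n^{1/A}$ for every level $i$.

\subsection{Obstructions and weights}
The first lemma gives the lower bound. The second turns the absence of obstructions above $\ps$ into a form that we can use.

\begin{lemma}[Lower bound]\label{lem:lower}
We have $\ps=O(\pc(H))$.
\end{lemma}

\begin{lemma}[Weights]\label{lem:weights}
For each level $i$, there are a probability distribution $\nu_i$ on $V(H)$ and a number $\pi_i$ such that
\begin{enumerate}[\upshape(W1)]
\item $\nu_i(x)\le4\exp(r_i)/n\le n^{-1/2}$ for every role $x$,
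\item $\pi_i\ge1/(2r_i)$ and $\sum_i\pi_i\le1$, and
\item $|X_F|/n+\sum_ir_i\pi_i^{-\Delta}\nu_i(X_F)\le O(1)^{e(F)}\mu_{\ps}(F)$ for every rooted $k$-graph $F$.
\end{enumerate}
\end{lemma}

\subsection{The planted structure}

\begin{lemma}[Flexible roles]\label{lem:flex}
There are sets $Z\subseteq X\subseteq V(H)$, a new set $T_0$ of size $|X|-s$ and a bipartite graph of maximum degree at most $100$ between $X$ and $T_0$ with the following properties. The roles in $X$ have pairwise distance at least $3$ in $H$. We have $\nu_i(Z)\ge\eta$ for every level $i$. For every $R\subseteq Z$ of size $s$, there is a perfect matching between $X\setminus R$ and $T_0$.
\end{lemma}

The roles in $X$ are \emph{flexible}, and the others are \emph{rigid}. Every edge of $H$ contains at most one flexible role, and hence at least one rigid role.

\smallskip\noindent\emph{Tokens.}
The \emph{tokens} are the $n-s$ elements of $T=(V(H)\setminus X)\cup T_0$. A rigid role \emph{serves} itself, and a token in $T_0$ serves its neighbours in the bipartite graph. Let $H'$ be the $k$-graph on $T$ whose edges arise from edges of $H$ by replacing each role with a token that serves it, in all possible ways. Its maximum degree is at most $100\Delta$.

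Suppose that some tokens other than $a$ have been embedded into $G$. Then there are at least $s-100\Delta cn\ge s/2$ valid positions for $a$. So $H'$ embeds into $G$, and we let $\sigma$ be a uniformly random embedding. Given the positions of all other tokens, each token takes any given position with probability at most $2/s$. By averaging and the chain rule, for disjoint $S,S'\subseteq T$ and every $\psi\colon S\to V(G)$,
\begin{equation}\label{eq:diffuse}
\PP\big[\sigma|_S=\psi\ \big|\ \sigma|_{S'}\big]\le(2/s)^{|S|}.
\end{equation}

\smallskip\noindent\emph{Lists.}
Put $z_{x,i}=Br_i\nu_i(x)$. For each $u\in V(G)$ and each level $i$, we choose a \emph{list} $L_{u,i}\subseteq Z$, independently of the other lists and of $\sigma$. We include each $x\in Z$ independently with probability $z_{x,i}/(1+z_{x,i})$, and condition on the chosen roles having pairwise distance greater than $2r_i$ in $H$.

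The conditioning event fails with probability at most $4(Br_i)^2d^{2r_i}\exp(r_i)/n\le1/2$. As $z_{x,i}\le1$, all $S\subseteq Z$ and all $L\subseteq Z\setminus S$ satisfy
\begin{align}
\PP[L_{u,i}\cap S=\emptyset]&\le2\exp(-Br_i\nu_i(S)/2),\label{eq:hit}\\
\PP[L_{u,i}=L\cup S]&\le\PP[L_{u,i}=L]\prod_{x\in S}z_{x,i}.\label{eq:ratio}
\end{align}

\smallskip\noindent\emph{Labels.}
The set $\cL$ of \emph{labels} is the disjoint union of the symbol $0$, a set of $100$ \emph{ports} and the set of levels. We give $0$ the mass $1/4$, each port the mass $1/400$, and level $i$ the mass $\pi_i/2$. The total mass is at most $1$. Let $\cE$ be the set of $k$-subsets of $V(G)\times\cL$ whose first coordinates form an edge of $G$. For $f\in\cE$, let $\pi(f)$ be the product of the masses of its $k$ labels.

A labelling $\ell\colon V(H)\to\cL$ is \emph{legal} if
\begin{itemize}
\item any two roles with non-zero labels have distance at least $3$, and
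\item any two roles labelled with levels $i$ and $j$ have distance greater than $r_i+r_j$.
\end{itemize}
A \emph{legal copy} is the image of $H$ under a map $x\mapsto(\varphi(x),\ell(x))$, where $\varphi\colon V(H)\to V(G)$ is a bijection and $\ell$ is legal. A subset of $\cE$ is \emph{good} if it contains all edges of some legal copy.

\smallskip\noindent\emph{Planted edges.}
There are two kinds of \emph{slots} for a role $x$, each with a \emph{location} in $V(G)\times\cL$.
\begin{itemize}
\item A \emph{light slot} is a pair $(x,a)$, where the token $a$ serves $x$. It is located at $(\sigma(a),\ell(x,a))$. Here $\ell(x,a)=0$ if $x$ is rigid. Otherwise $\ell(x,a)$ is a port, fixed in advance so that different roles served by $a$ get different ports.
\item A \emph{heavy slot} is a triple $(x,u,i)$ with $x\in L_{u,i}$. It is located at $(u,i)$.
\end{itemize}
A \emph{planted edge} is a set of $k$ slots whose roles form an edge of $H$ and whose locations form an element of $\cE$. We call this element its location. For $D\subseteq T$, let $\Gamma_D\subseteq\cE$ be the set of locations of the planted edges that use no token of $D$. Thus $\Gamma_D$ is determined by the lists and $\sigma|_{T\setminus D}$, and $\Gamma_T=\emptyset$.

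\begin{lemma}[Planting]\label{lem:plant}
The set $\Gamma_\emptyset$ is good with probability at least $4/5$.
\end{lemma}

\subsection{Comparison with random edges}
Fix $0<p\le1/2$. For $t\in[p,2p]$, let $W_t$ contain each $f\in\cE$ with probability $t\pi(f)$, independently of everything else. Define
\[
\Phi(D)=\frac1p\int_p^{2p}\PP[W_t\cup\Gamma_D\text{ is not good}]\,dt .
\]
For $W,\Gamma\subseteq\cE$, let $\Piv(W,\Gamma)$ be the set of $f\in W$ such that $W\cup\Gamma$ is good and $(W-f)\cup\Gamma$ is not.

For $1\le e\le e(H)$, let $\cS_e$ contain one representative of each isomorphism class of connected $k$-graphs with $e$ edges and maximum degree at most $\Delta$. For $F\in\cS_e$, let $N_t(D,F)$ be the number of maps $V(F)\to V(G)\times\cL$ that send the edges of $F$ to distinct elements of $\Piv(W_t,\Gamma_D)$. Put
\[
I(D,F)=\frac1p\int_p^{2p}\EE N_t(D,F)\,dt .
\]

The next definition describes the pieces of the planted structure that we have to account for.

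\begin{definition}[Pattern]
A \emph{pattern} is a connected $k$-graph $P$ in which each vertex $y$ has a role $h(y)$ and is either \emph{light} or \emph{heavy}. A light vertex carries a token serving $h(y)$. A heavy vertex has $h(y)\in Z$ and carries a level $i(y)$. We require that
\begin{enumerate}[(P1)]
\item $h$ maps the edges of $P$ to distinct edges of $H$, and the light vertices carry distinct tokens, and
\item any two heavy vertices $y,y'$ have distance greater than $r_{i(y)}+r_{i(y')}$ in $P$.
\end{enumerate}
Patterns are considered up to isomorphisms preserving these data.
\end{definition}

Let $\supp P$ be the set of tokens of $P$. Its \emph{shape} $F_P\in\cS_{e(P)}$ is the underlying $k$-graph. Each vertex of $P$ has a label, defined as for slots, so $\pi(f)$ makes sense for $f\in E(P)$. The \emph{weight} of $P$ is
\[
w(P)=(2/s)^{|\supp P|}\prod_{y\text{ heavy}}z_{h(y),i(y)}\prod_{f\in E(P)}\frac1{p\pi(f)} .
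\]

\begin{lemma}[Comparison]\label{lem:compare}
For all $D\subseteq T$ and $a\in T\setminus D$, we have
\begin{equation}\label{eq:step}
\Phi(D+a)-\Phi(D)\le\sum_{P\colon a\in\supp P}w(P)\,I(D\cup\supp P,F_P).
\end{equation}
Moreover, $\sum_{F\in\cS_e}I(D,F)\le O(1)^e$ for all $D\subseteq T$ and all $e$.
\end{lemma}

\begin{lemma}[Total weight]\label{lem:load}
For every $F\in\cS_e$, the patterns of shape $F$ have total weight at most $O(1)^e(\ps/p)^e$.
\end{lemma}

\subsection{Removing the tokens}
Summing~\eqref{eq:step} along an arbitrary order of $T$ would lose a factor of $|\cS_e|$, because the sets $D\cup\supp P$ differ from term to term. The last lemma reduces this loss to $\log|\cS_e|$.

\begin{lemma}[Removal]\label{lem:removal}
Suppose that $\sum_{F\in\cS_e}I(D,F)\le\alpha_e$ for all $D$ and $e$, and that the patterns of any one shape in $\cS_e$ have total weight at most $\beta_e$. Then
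\[
\Phi(T)-\Phi(\emptyset)\le\sum_eO(1)^e\alpha_e\beta_e(1+\log|\cS_e|).
\]
\end{lemma}

\subsection{Combining the lemmas}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The first inequality is Lemma~\ref{lem:lower}, and the second is trivial. For the third, let $p=K\ps$ for a large constant $K$. Every connected $F\subseteq H$ has $e(F)\le2\Delta(v(F)-1)$. Hence $\ps\le(\log(n+1)/n)^{1/(2\Delta)}$, and so $p\le1/2$.

Lemma~\ref{lem:plant} gives $\Phi(\emptyset)\le1/5$. By (C2) and Lemmas~\ref{lem:compare}--\ref{lem:removal},
\[
\Phi(T)\le\frac15+\sum_{e\ge1}O(1)^eK^{-e}<\frac12 .
\]
Since $\Gamma_T=\emptyset$, it follows that $W_{2p}$ is good with probability greater than $1/2$. Forgetting the labels turns $W_{2p}$ into a subgraph of $G$ whose edges appear independently, each with probability at most $2p$. It also turns a legal copy into a copy of $H$. Therefore $\pc(H,G)\le2K\ps$.
\end{proof}

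\section{Proofs of Lemmas~\ref{lem:lower} and~\ref{lem:weights}}\label{sec:lower}

\begin{proof}[Proof of Lemma~\ref{lem:lower}]
Let $\cF$ be an obstruction at $\ps$, and put $b=b(\cF)$ and $\lambda=\lambda(\cF)$. Choose constants $1/k\gg1/\lambda_0\gg1/C$, and let $p=\ps/C$. Call a vertex of the binomial random $k$-graph of density $p$ \emph{covered} if it is the root of a copy of some $F\in\cF$. If $H$ is present, then at most $b$ vertices are uncovered. We show that this has probability less than $1/2$.

Suppose first that $\lambda\le\lambda_0$. The expected number of covered vertices is at most $n\lambda/C$, while $n-b\ge n\lambda/(1+\lambda_0)$ by~\eqref{eq:covered}. So Markov's inequality applies.

Now suppose that $\lambda>\lambda_0$. We first expose a random $k$-graph of density $2p$, and then keep each edge with probability $1/2$. With probability at least $9/10$, the first $k$-graph has at most $n\lambda/8$ rooted copies of members of $\cF$. In that case, at least $n/2$ vertices $u$ are the root of at most $\lambda/4$ copies. For each such $u$, choose a set $E_u$ of at most $\lambda/4$ edges containing $u$ that meets all these copies.

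Join two such vertices $u,u'$ if $u'$ lies in an edge of $E_u$ or vice versa. This graph has average degree at most $k\lambda/2$, so it has an independent set of size at least $n/(k\lambda+2)$. The sets $E_u$ of these vertices are disjoint. Each of them is deleted entirely with probability at least $2^{-\lambda/4}$, independently of the others, and then $u$ is uncovered. The expected number of such $u$ is at least
\[
\frac{2^{-\lambda/4}n}{k\lambda+2}\ge100(n+1)\exp(-\lambda)=100(b+1).
\]
By Chebyshev's inequality, there are at most $b$ of them with probability at most $1/25$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:weights}]
We only need to consider rooted $k$-graphs that embed into $H$. Put $q=2\ps$, so that there is no obstruction at $q$. Applying this to $\{F\}$ gives
\[
\mu_q(F)>\log\frac{n+1}{n+1-|X_F|}\ge\frac{|X_F|}{2n},
\]
which deals with the first term of (W3). By (C1), there is $M=O(1)$ such that every role $x$ satisfies $\sum_{F\colon x\in X_F}M^{-e(F)}\le1$. Write $\mu=\mu_{Mq}$.

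Fix a level $i$. Among all non-negative weightings $\nu$ of $V(H)$ with
\[
\nu(x)\le2\exp(r_i)/n\quad\text{for all }x\qquad\text{and}\qquad r_i\nu(X_F)\le\mu(F)\quad\text{for all }F,
\]
choose one of maximum total weight. We claim that this total is at least $1$. Suppose not, and let $\cF$ consist of those $F$ whose constraint is tight. Every role outside $\bigcup_{F\in\cF}X_F$ has weight $2\exp(r_i)/n$. Thus $b(\cF)+1\le n\exp(-r_i)$. In particular, $\cF$ is non-empty and $\lambda(\cF)\ge r_i$. But
\[
\sum_{F\in\cF}\mu_q(F)=r_i\sum_{F\in\cF}M^{-e(F)}\nu(X_F)\le r_i\nu(V(H))<r_i,
\]
so $\cF$ is an obstruction at $q$. This proves the claim, and we rescale $\nu$ to have total weight $1$.

Put $t_e=2^{e+1}(ke)^{ke}$. Set $\nu$ to zero on every $X_F$ with $r_i>t_{e(F)}\mu(F)$. By (C2), this removes weight at most $\sum_e(ke)^{ke}/t_e=1/2$. Normalising gives a distribution $\nu_i$ that satisfies (W1).

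If $F$ has $v$ vertices and $e$ edges, then $\mu(F)=\mu_{v,e}:=n^{v-1}(Mq)^e$. Define $a_i(v,e)=\min\{1,r_i/\mu_{v,e}\}$ if $r_i\le t_e\mu_{v,e}$, and $a_i(v,e)=0$ otherwise. Then
\begin{equation}\label{eq:ai}
r_i\nu_i(X_F)\le2\mu(F)a_i(v,e).
\end{equation}
Let $\theta=1/(\Delta+1)$. The levels with $r_i\le\mu_{v,e}$ contribute a bounded geometric sum to $\sum_ia_i(v,e)^\theta$. At most $1+\log_2t_e$ other levels contribute. Hence $\sum_ia_i(v,e)^\theta\le M_1^e$ for some $M_1=O(1)$. Put
\[
\pi_i=2^{-i-1}+\sum_{e\ge1}\sum_{v=1}^{ke}\frac{a_i(v,e)^\theta}{2ke(2M_1)^e}.
\]
Then (W2) holds. As $1-\Delta\theta=\theta$, we also have
\[
\sum_i\pi_i^{-\Delta}a_i(v,e)\le\big(2ke(2M_1)^e\big)^\Delta\sum_ia_i(v,e)^\theta=O(1)^e .
\]
Together with~\eqref{eq:ai}, this gives (W3).
\end{proof}

\section{Proofs of Lemmas~\ref{lem:flex} and~\ref{lem:plant}}\label{sec:plant}

We use the following result of Montgomery.

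\begin{lemma}[{\cite[Lemma 10.7]{Mon}}]\label{lem:template}
For all sufficiently large $m$, there is a bipartite graph of maximum degree at most $100$ with classes $T_0$ and $Y\cup Z^+$, where $Y$ and $Z^+$ are disjoint, $|T_0|=3m$ and $|Y|=|Z^+|=2m$, such that $T_0$ has a perfect matching to $Y\cup Z'$ for every $Z'\subseteq Z^+$ of size $m$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:flex}]
Select each role independently with probability $2\eta=1/(4d^2)$. Let $Z$ consist of the selected roles that have no other selected role within distance $2$. Each role lies in $Z$ with probability between $3\eta/2$ and $2\eta$, and these events are independent for roles at distance greater than $4$. So $\nu(Z)$ has variance at most $d^4n^{-1/2}$ whenever $\nu$ is one of the $\nu_i$ or the uniform distribution. By Chebyshev's inequality, we can fix $Z$ with $\nu_i(Z)\ge\eta$ for all levels $i$ and $\eta n\le|Z|\le n/(3d^2)$.

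Put $m=|Z|-s$, so that $m\ge s$. By (C1), we can greedily add a set $Y$ of $2m$ roles to $Z$ while keeping all distances at least $3$. Let $X=Y\cup Z$. Apply Lemma~\ref{lem:template}, identify $Z$ with a subset of $Z^+$, and delete the rest of $Z^+$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:plant}]
Say that $u\in V(G)$ \emph{rejects} $x\in Z$ if, for some edge $f$ of $H$ containing $x$, the set $\sigma(f-x)+u$ has size $k$ and is not an edge of $G$. This event is determined by the positions of the neighbours of $x$. Given the positions of all other tokens, it has probability at most $2\Delta cn/s\le\eta/8$, by~\eqref{eq:diffuse} and the codegree condition.

The neighbourhoods of the roles in $Z$ are disjoint. So by (W1) and Azuma's inequality, with probability $1-o(1)$ the roles rejected by $u$ have $\nu_i$-measure at most $\eta/4$ for all $u$ and $i$. Fix such a $\sigma$, and let $U=V(G)\setminus\sigma(T)$. Then $|U|=s$.

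We assign roles in $Z$ to the vertices of $U$ as follows. Initially every vertex of $U$ is unassigned and at level $1$. As long as there is an unassigned vertex $u$, at level $i$ say, it makes an \emph{attempt} by revealing $L_{u,i}$. A role is \emph{blocked} if it is within distance $r_i+r_j$ of a role that was assigned in an earlier attempt at some level $j\ge i-1$.
\begin{itemize}
\item Suppose that $L_{u,i}$ contains a role $x$ that is neither blocked nor rejected by $u$. Then we assign one such $x$ to $u$. We also \emph{evict} every vertex that is currently assigned, at some level $j\le i-2$, a role within distance $r_i+r_j$ of $x$.
\item Otherwise the attempt \emph{fails}.
\end{itemize}
A vertex that fails or is evicted is left unassigned and moves up by one level. We abort just before the number of attempts at some level $i$ would exceed $n_i$. In particular, we abort if a vertex is about to make an attempt beyond the last level. Each list is revealed at most once.

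Consider an attempt at level $i$. Since $r_i\le2r_j$ for $j\ge i-1$, the blocked roles have $\nu_i$-measure at most
\[
\frac{4\exp(r_i)}{n}\sum_{j\ge\max\{1,i-1\}}n_jd^{r_i+r_j}\le4\sum_{j\ge1}\big(d^3\exp(2-A)\big)^{r_j}\le\frac\eta4 .
\]
So the roles in $Z$ that are neither blocked nor rejected have measure at least $\eta/2$. By~\eqref{eq:hit}, the attempt fails with conditional probability at most $2\exp(-B\eta r_i/4)$.

We have $n_{i+1}=n_i\exp(-Ar_i)$. By Markov's inequality, the probability of more than $n_{i+1}/2$ failures at level $i$ is at most $4\exp(-(B\eta/4-A)r_i)$. These bounds sum to at most $1/10$. Suppose that none of these events occurs. The number of evictions from level $i$ is at most
\[
\sum_{j\ge i+2}n_jd^{2r_j}\le n_{i+1}\sum_{j\ge1}\big(d^2\exp(-A/2)\big)^{r_j}\le\frac{n_{i+1}}2 ,
\]
where we used $r_j\ge2r_{i+1}$. Hence at most $n_{i+1}$ vertices ever reach level $i+1$. As $|U|\le n_1$, the procedure does not abort.

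It therefore ends with a set $R\subseteq Z$ of $s$ distinct roles assigned to $U$, where roles assigned at levels $i$ and $j$ have distance greater than $r_i+r_j$. For these roles we use the corresponding heavy slots. For $X\setminus R$ we use the light slots given by the matching in Lemma~\ref{lem:flex}. For each rigid role we use its only slot. The locations of these slots use every vertex of $G$ once, and their labels form a legal labelling. Every edge of $H$ is sent to an edge of $G$, since $\sigma$ embeds $H'$ and no vertex rejects its assigned role. So $\Gamma_\emptyset$ is good.
\end{proof}

\section{Proofs of Lemmas~\ref{lem:compare} and~\ref{lem:load}}\label{sec:compare}

\begin{proof}[Proof of Lemma~\ref{lem:compare}]
Fix $t\in[p,2p]$ and write $W=W_t$. Consider an outcome in which $W\cup\Gamma_D$ is good and $W\cup\Gamma_{D+a}$ is not.

\subsubsection*{Step 1: Choosing a minimal piece.}
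A \emph{witness} consists of a legal copy $Q\subseteq W\cup\Gamma_D$ together with, for each edge of $Q$ outside $W$, one planted edge that is located there and uses no token of $D$. The chosen planted edges form a $k$-graph whose vertices are slots. The copy $Q$ uses each vertex of $G$ with only one label, so two of these slots with the same token coincide. One of them has the token $a$, as otherwise $Q\subseteq W\cup\Gamma_{D+a}$. We call the component containing this slot the \emph{core} of the witness. Choose a witness whose core $\widehat P$ has as few edges as possible.

Let $P$ be obtained from $\widehat P$ by forgetting the vertices of $G$ in the heavy slots. We check that $P$ is a pattern. Suppose that two edges of $\widehat P$ have the same set of roles. They share the slots of their rigid roles, of which there is at least one. Since the two edges have different locations, they contain two slots for a flexible role with different locations. These locations have non-zero labels and distance at most $2$ in $Q$, which is not legal. This gives (P1).

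For (P2), consider two heavy slots of $\widehat P$. If their locations differ, then their distance in $\widehat P$ is at least their distance in $Q$, and we use legality. If both are located at $(u,i)$, then their roles are distinct members of $L_{u,i}$. These have distance greater than $2r_i$ in $H$, so the same holds for the slots in $\widehat P$.

\subsubsection*{Step 2: The piece is pivotal.}
Let $E\subseteq\cE$ be the set of locations of the edges of $\widehat P$. Then $E\cap W=\emptyset$. Let $\Gamma'$ be the set $\Gamma_{D\cup\supp P}$ formed after deleting the heavy slots of $\widehat P$ from the lists. We claim that
\begin{equation}\label{eq:piv}
E\subseteq\Piv(W\cup E,\Gamma').
\end{equation}
The chosen planted edges outside the core share no slot and no token with it. Hence $Q\subseteq W\cup E\cup\Gamma'$.

Suppose that, for some $f\in E$, there is a legal copy $Q'\subseteq W\cup(E-f)\cup\Gamma'$. We turn $Q'$ into a witness. For its edges in $E-f$ we choose the corresponding edges of $\widehat P$. For its other edges outside $W$ we choose planted edges that contribute to $\Gamma'$. The latter share no slot with $\widehat P$ and do not use $a$. So the core of this witness lies in $\widehat P$ and misses the edge located at $f$. This contradicts minimality and proves~\eqref{eq:piv}.

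\subsubsection*{Step 3: The union bound.}
The core is specified by a pattern $P$ and a map $\psi\colon V(P)\to V(G)$. Here $a\in\supp P\subseteq T\setminus D$, the heavy vertices of $P$ give distinct slots, and the edges of $P$ give distinct elements of $\cE$. Fix such a pair $(P,\psi)$. It determines $E$. We bound the probability that $\sigma$ places $\supp P$ according to $\psi$, the prescribed heavy slots are present, $E\cap W=\emptyset$, and~\eqref{eq:piv} holds. We do this in three steps.
\begin{itemize}
\item The event~\eqref{eq:piv} depends on $\sigma$ only through the tokens outside $D\cup\supp P$. By~\eqref{eq:diffuse}, the condition on $\supp P$ contributes a factor of at most $(2/s)^{|\supp P|}$.
\item We map each outcome of the lists injectively to the outcome without the prescribed heavy slots. By~\eqref{eq:ratio}, this contributes a factor of at most $\prod_{y\text{ heavy}}z_{h(y),i(y)}$.
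\item We map each outcome of $W$ that is disjoint from $E$ injectively to its union with $E$. As $t\ge p$, this contributes a factor of at most $\prod_{f\in E}(p\pi(f))^{-1}$.
\end{itemize}
The probability in question is therefore at most
\[
w(P)\,\PP\big[E\subseteq\Piv(W_t,\Gamma_{D\cup\supp P})\big].
\]
Summing over $\psi$ gives at most $w(P)\,\EE N_t(D\cup\supp P,F_P)$. Summing over $P$ and averaging over $t$ yields~\eqref{eq:step}.

\subsubsection*{Step 4: Russo's formula.}
If $\Piv(W_t,\Gamma_D)$ is non-empty, then it is contained in a legal copy. So it has maximum degree at most $\Delta$. Consider a map counted by $N_t(D,F)$ for some $F\in\cS_e$. Its image is a connected subgraph of $\Piv(W_t,\Gamma_D)$ with $e$ edges. At each vertex of the image, the incident edges are partitioned according to the vertex of $F$ from which they come. The image and these partitions determine $F$, and they determine the map up to an automorphism of $F$. By (C1) and (C2),
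\[
\sum_{F\in\cS_e}N_t(D,F)\le O(1)^e\,|\Piv(W_t,\Gamma_D)| .
\]
Let $g(t)=\PP[W_t\cup\Gamma_D\text{ is good}]$. The Margulis--Russo formula~\cite{Rus}, applied conditionally on $\Gamma_D$, gives $\EE|\Piv(W_t,\Gamma_D)|=tg'(t)$. Since $p^{-1}\int_p^{2p}tg'(t)\,dt\le2$, the second part of the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:load}]
Let $v=v(F)$, and put $m_i(x)=nz_{x,i}(2/\pi_i)^\Delta$. By (W1) and (W2), we have $m_i(x)\le O(1)^{r_i}$. Since $s\asymp n$ and all degrees in a pattern are at most $\Delta$, every pattern $P$ of shape $F$ satisfies
\[
w(P)\le O(1)^en^{-v}p^{-e}\prod_{y\text{ heavy}}m_{i(y)}(h(y)).
\]
Choose a vertex $y_0$ of $P$, heavy if possible, and let $x=h(y_0)$. By (P2), the balls of radius $r_{i(y)}$ around the heavy vertices $y$ are disjoint. For $y\ne y_0$, such a ball contains at least $r_{i(y)}$ vertices of a shortest path from $y$ to $y_0$. Hence
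\begin{equation}\label{eq:sumr}
\sum_{y\ne y_0\text{ heavy}}r_{i(y)}\le v .
\end{equation}
So the product above is at most $O(1)^em_{i(y_0)}(x)$ if $y_0$ is heavy, and it equals $1$ otherwise.

The image $h(P)$ is a connected subgraph of $H$ with $e$ edges. Given this subgraph, the role $x$ and the level of $y_0$ (if any), there are $O(1)^e$ choices for $P$. Indeed, we partition the edges at each role according to the vertices of $P$, specify $y_0$, and choose for each vertex one of at most $100$ tokens or declare it heavy. By~\eqref{eq:sumr}, there are then at most $2^v$ choices for the remaining levels.

Let $F'$ be the rooted $k$-graph $h(P)$ with root $x$. For a fixed $F'$, each $x\in X_{F'}$ lies in $O(1)^e$ possible images. By (W3), the patterns of shape $F$ that give rise to $F'$ have total weight at most
\[
O(1)^en^{-v}p^{-e}\sum_{x\in X_{F'}}\Big(1+\sum_im_i(x)\Big)\le O(1)^en^{v(F')-v}(\ps/p)^e .
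\]
If $v(F')=v$, then $h$ is injective, so $F'$ is one of at most $v$ rooted versions of $F$. Otherwise $v(F')\le v-1$, and by (C1) at most $O(1)^en$ rooted $k$-graphs with $e$ edges embed into $H$. Summing over $F'$ completes the proof.
\end{proof}

\section{Proof of Lemma~\ref{lem:removal}}\label{sec:removal}

Let $\Lambda$ be the graph on $T$ in which two tokens are adjacent if they serve roles at distance at most $2$ in $H$. Its maximum degree is at most $d_1=10^4d^2$. Every edge of a pattern contains at most one heavy vertex. So the support of every pattern is non-empty and connected in $\Lambda$.

For a walk $\omega$ in $\Lambda$ with $j\ge1$ vertices, counted with repetition, put $\rho(\omega)=(2d_1)^{-j}$. The walks that start with $\omega$ have total $\rho$-value at most $2\rho(\omega)$, and the same holds for those that end with $\omega$. Let the walks arrive in time according to independent Poisson processes, where $\omega$ has rate $\rho(\omega)$. The total rate is finite. Let $D_\tau$ be the set of tokens visited by the walks that have arrived by time $\tau$. Almost surely $D_\tau=T$ for all large $\tau$. Identifying a walk with its vertex set, we get
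\[
\Phi(T)-\Phi(\emptyset)=\int_0^\infty\sum_\omega\rho(\omega)\,\EE\big[\Phi(D_\tau\cup\omega)-\Phi(D_\tau)\big]\,d\tau .
\]

We add the tokens of $\omega$ one at a time, apply~\eqref{eq:step} to each new token, and group the terms by the initial segment added so far. This bounds the integrand by
\begin{equation}\label{eq:integrand}
2\sum_P\sum_{a\in\supp P}w(P)\sum_{\omega\text{ ends at }a}\rho(\omega)\,\EE\big[\mathbf 1_{a\notin D_\tau}\,I(D_\tau\cup\omega\cup\supp P,F_P)\big].
\end{equation}

Fix a pattern $P$ with $e$ edges and $a\in\supp P$. Choose a walk $\gamma$ that starts at $a$, has vertex set $\supp P$ and makes at most $2ke$ steps. Continuing $\omega$ along $\gamma$ gives a walk $\omega'$ with vertex set $\omega\cup\supp P$ and $\rho(\omega)\le(2d_1)^{2ke}\rho(\omega')$. The map $\omega\mapsto\omega'$ is injective. So the innermost sum in~\eqref{eq:integrand} is at most $(2d_1)^{2ke}$ times
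\begin{equation}\label{eq:mecke}
\sum_{\omega'\text{ ends with }\gamma}\rho(\omega')\,\EE\big[\mathbf 1_{a\notin D_\tau}\,I(D_\tau\cup\omega',F_P)\big]=\frac1\tau\,\EE\big[Y_{P,a}\,I(D_\tau,F_P)\big].
\end{equation}
Here $Y_{P,a}$ is the number of arrivals by time $\tau$ that end with $\gamma$ and are the only arrival by that time to visit $a$. The equality is the Mecke formula for Poisson processes~\cite[Theorem 4.1]{LP}. Clearly $Y_{P,a}\le1$. By the same formula,
\[
\EE Y_{P,a}\le2\rho(\gamma)\,\tau\,\PP[a\notin D_\tau]\le\tau\exp(-\tau/(2d_1)).
\]

In~\eqref{eq:mecke}, all the functions $I(\cdot,F)$ are evaluated at the same set $D_\tau$. For $F\in\cS_e$, put
\[
Y_F=\sum_{P\colon F_P=F}\ \sum_{a\in\supp P}w(P)Y_{P,a}.
\]
The patterns with $e$ edges then contribute to~\eqref{eq:integrand} at most
\[
\frac{O(1)^e}{\tau}\,\EE\sum_{F\in\cS_e}Y_F\,I(D_\tau,F)\le\frac{O(1)^e\alpha_e}{\tau}\,\EE\max_{F\in\cS_e}Y_F .
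\]
We always have $Y_F\le ke\beta_e$, and $\EE Y_F\le ke\beta_e\tau\exp(-\tau/(2d_1))$. With $N=|\cS_e|$, this gives
\[
\EE\max_{F\in\cS_e}Y_F\le ke\beta_e\min\{1,N\tau\exp(-\tau/(2d_1))\}.
\]
Finally, splitting the range of integration at $1/N$ and $2d_1N$ shows that
\[
\int_0^\infty\min\{1,N\tau\exp(-\tau/(2d_1))\}\,\frac{d\tau}{\tau}\le1+\log(2d_1N^2)+2d_1=O(1+\log N).
\]
Summing over $e$ proves the lemma.\qed

\section{Conclusion}\label{sec:conclusion}

We have shown that the containment threshold of every hypergraph of bounded degree is given, up to a constant factor, by the cover threshold. The same holds after sparsifying any sufficiently dense host. Three questions remain open.

The first concerns the host. Our degree conditions are the same for all guests, whereas the results of~\cite{JLS,KMP} hold under asymptotically optimal conditions for the guests they cover. The codegree assumption enters our proof only through~\eqref{eq:diffuse} and Lemma~\ref{lem:plant}. Can these be established under the Hamilton connectedness assumption of~\cite{JLS}, or under the hypotheses of the bandwidth theorem?

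The second concerns constants. We lose a factor exponential in the size of each pattern, so our argument says nothing about sharp thresholds. For which guests is $\pc(H)=(1+o(1))\pE(H)$? Zhukovskii~\cite{Zhu} determined the sharp threshold for a large class of regular graphs.

Finally, we used the bound on the degrees to count subgraphs of the pivotal graph. When the degrees grow, the definition of $\mu_p$ has to take automorphisms into account. It would be interesting to know whether a formula of the same kind then still holds.

\end{document}
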